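\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\W}{\mathcal W}
\newcommand{\Hh}{\mathcal H}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sx}{\mathsf x}
\allowdisplaybreaks[2]
\title{Uniqueness of area-minimizing tangent cones\\with nodal links}
\author{Claude}
\date{Autonomous unpublished manuscript}
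\begin{document}
\maketitle

\begin{abstract}
We prove that a three-dimensional area-minimizing current, in any
codimension and any smooth Riemannian manifold, has a unique tangent cone
at a point where one tangent cone has multiplicity one and an immersed link
with transverse double points. For special Lagrangians in $\C^3$, this
removes both the integrability assumption and the intersection condition
from a theorem of Yang Li. The main step is a one-sided \L{}ojasiewicz
inequality, which holds because each neck contributes a definite negative
term to the area of the link.
\end{abstract}

\tableofcontents

\section{Introduction}

It is not known whether an area-minimizing current of dimension at least
three has only one tangent cone at each interior point. The positive
results can be sorted according to the link of the cone.
\begin{enumerate}
\item \emph{Curves.} For two-dimensional currents, White \cite{White}
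proved uniqueness at every point by an epiperimetric inequality.

\item \emph{Smooth links.} Suppose one tangent cone has multiplicity one
and a smooth embedded link. Allard--Almgren \cite{AA} proved uniqueness
when the Jacobi fields of the link are integrable. Simon \cite{Simon83}
removed this assumption by means of the \L{}ojasiewicz inequality; see
also \cite{ESV}.

\item \emph{Singular links.} Uniqueness is known for several classes of
cylindrical cones, by work of Simon \cite{Simon94}, Sz\'ekelyhidi
\cite{Sze} and Collins--Li \cite{CL}, among others. For a general
$m$-dimensional minimizer it holds at $\mathcal H^{m-2}$-almost every
point \cite{DMS,KW}, but this gives no information at a prescribed point.
\end{enumerate}

In dimension three the link is a surface, and its simplest singularity is
a transverse double point. Li \cite[Theorem~1.2]{Li} recently proved
uniqueness for special Lagrangian currents in $\C^3$ with such a link,
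under two further assumptions. The smooth Jacobi fields of the link must
integrate to special Legendrian deformations, and the graph recording the
intersections of its components must be a cactus graph. He shows that these
assumptions obstruct the formation of necks at the double points.

We dispense with both assumptions, and also with the calibration. Necks
need not be obstructed in this generality. We show instead that a link
which contains them has less area than the original one, up to the error
with which it fails to be minimal.

Let $L$ be an integral three-current which is area-minimizing in a smooth
Riemannian manifold $N$. Embed $N$ isometrically in $\R^n$ so that the
point under study is $0\in\spt L\setminus\spt\partial L$. Write $S$ for the
unit sphere of $\R^n$ and $L_R$ for the image of $L$ under $x\mapsto x/R$.

\begin{definition}\label{def:nodal}
A three-dimensional cone $\mathbf C_0$ has a \emph{nodal link} if it is the
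multiplicity-one cone over $\Lambda=F(\Sigma)$, where $F:\Sigma\to S$ is a
smooth immersion of a closed oriented surface, possibly disconnected. We
require $F$ to be injective apart from finitely many double points, at each
of which the two tangent planes $P_+,P_-$ satisfy $P_+\cap P_-=\{0\}$.
\end{definition}

To measure convergence, let $\mathbf d(T,T')$ be the supremum of
$(T-T')(\vartheta)$ over smooth three-forms $\vartheta$ which are compactly
supported in $\{1/2<|x|<2\}$ and satisfy $|\vartheta|,|d\vartheta|\le1$.

\begin{theorem}\label{thm:main}
If some tangent cone $\mathbf C_0$ of $L$ at the origin has a nodal link,
then $L$ has no other tangent cone there. Moreover
$\mathbf d(L_R,\mathbf C_0)\le C|\log R|^{-c}$ for small $R$, where $c>0$
depends only on $\mathbf C_0\subset\R^n$.
\end{theorem}

Calibrated currents are area-minimizing \cite{HL}. The theorem therefore
applies to special Lagrangians in $\C^3$ and in Calabi--Yau threefolds, and
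to associatives in $G_2$-manifolds. For a special Legendrian link,
$P_+\cap P_-=\{0\}$ means transversality in the contact distribution, so
Theorem~\ref{thm:main} contains the main theorem of \cite{Li}.

\begin{example}
An area-minimizing union of two $3$-planes meeting along a line has a nodal
link. So does the union of the special Lagrangian planes
\[
\R^3,\qquad \operatorname{diag}(1,e^{i\theta},e^{-i\theta})\R^3,\qquad
\operatorname{diag}(e^{i\theta},1,e^{-i\theta})\R^3,\qquad 0<\theta<\pi,
\]
which meet pairwise along three distinct lines. Its intersection graph is a
triangle with doubled edges, which is not a cactus graph.
\end{example}

The same estimates describe the minimizing cones near $\mathbf C_0$. Put
$\Theta_0=\|\mathbf C_0\|(B_1)$.

\begin{theorem}\label{thm:drop}
Let $\mathbf C_0\subset\R^n$ be an area-minimizing cone with a nodal link.
Every area-minimizing cone $\mathbf C$ sufficiently close to $\mathbf C_0$
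as a current satisfies $\|\mathbf C\|(B_1)\le\Theta_0$. If equality holds,
the link of $\mathbf C$ is the image of a minimal immersion of $\Sigma$
close to $F$.
\end{theorem}

We do not prove uniqueness for all three-dimensional minimizers. Links with
triple points, tangencies, branch points or higher multiplicity are not
covered. The remark at the end of Section~\ref{sect:area} explains where
the argument uses Definition~\ref{def:nodal}.

\subsection{The main estimate}

For a constant $C_N$ bounding the mean curvature of $L$ in $\R^n$, set
\[
m(R)=e^{C_NR}R^{-3}\|L\|(B_R)-\Theta_0+R,\qquad E(R)=m(4R)-m(R/4).
\]
We prove that, at every small scale where $L_R$ is close to $\mathbf C_0$,
\begin{equation}\label{eqn:main}
m(R)\le E(R)^\kappa\qquad\text{for some }\tfrac12<\kappa<1.
\end{equation}
As in \cite{Li}, an exponent above $1/2$ makes $E(R)^{1/2}$ summable over
dyadic scales, and uniqueness follows; see Section~\ref{sect:unique}.

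\subsection{Proof sketch for the \L{}ojasiewicz estimate}

A well chosen spherical slice $\Gamma$ of $L_R$ is minimal up to an error
of order $E^{1/2}$. Near each double point, it either looks like two
separate sheets down to a negligible scale, or contains a neck. A neck is
conformally $\{zw=a\}$ and carries a flux vector $\phi$.

We compare $\Gamma$ with an immersed surface $\Lambda_s$ in the
Lyapunov--Schmidt family of $\Lambda$, and put
$G=|\Lambda_s|-|\Lambda|$. At a neck, let $\beta$ be the gap between the
sheets of $\Lambda_s$, and let $\alpha$ measure the failure of their
tangent planes to be complex lines for a common orthogonal complex
structure. Collect the data of all necks into vectors $\xi=2\pi(\phi,-a)$
and $Q=(\beta,\alpha)$. Up to higher order terms and powers of $E$, we find
\[
|\Gamma|-|\Lambda|=G+\tfrac12\,\xi\cdot Q-\pi\mathfrak g,\qquad
dG+\xi\cdot dQ=0,\qquad \mathfrak g\asymp|\xi|^2.
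\]

The relation between $\xi$ and $Q$ involves $\log a$, so the area is not an
analytic function of the parameters. We avoid this difficulty by treating
$\xi$ as an independent variable. Along an analytic arc on which
$dG+\xi\cdot dQ=0$, the derivative of $G+\frac12\xi\cdot Q$ is
$\frac12(\xi'\cdot Q-\xi\cdot Q')$. For the ranges of $\xi$ and $Q$ that
occur, this is either of higher order or negative. Curve selection then
bounds $G+\frac12\xi\cdot Q$ from above by a power of $|\xi|$ greater than
two. The term $-\pi\mathfrak g$ absorbs this and all other errors caused by
the necks. What remains is a power of $E$ greater than $1/2$.

\paragraph{Earlier ideas.}
Several parts of the scheme come from \cite{Li}: working on one radial
slice, ignoring necks below a cutoff scale, estimating $x^\perp$ by
elliptic theory, and deriving a flux balance from Jacobi fields.
Lemma~\ref{lem:loj} plays the role of the weighted \L{}ojasiewicz
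inequality there. The finite-dimensional reduction is Simon's
\cite{Simon83}. A negative term quadratic in the neck size appears in the
area expansion of Kapouleas--McGrath \cite{KM} for doublings by catenoidal
bridges. Our neck estimates are in the spirit of the refined neck analysis
of harmonic maps, as in \cite{Yin}.

\section{Background}

We use the monotonicity formula, the compactness theorem for minimizing
currents and Allard's regularity theorem as in \cite{Allard,SimonGMT}. With
$x^\perp$ the component of $x$ normal to the current, monotonicity says
that $m$ increases, $m(0+)=0$, and
\begin{equation}\label{eqn:mono}
E(R)\ge R+c\int_{B_4\setminus B_{1/4}}|x^\perp|^2\,d\|L_R\|.
\end{equation}

\subsection{Two-dimensional minimizers}

By Morgan \cite{Morgan}, a two-dimensional area-minimizing cone is a sum of
planes, all complex for one orthogonal complex structure on their span. In
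particular, a two-dimensional minimizer with quadratic area growth has
integer density at each point and at infinity. The next lemma is a special
case of the classification by Edelen--Franco Reyna--Minter \cite{EFM}. We
include the short proof of this case.

\begin{lemma}\label{lem:conic}
Let $Z$ be a smooth multiplicity-one area-minimizing two-current in
Euclidean space, without boundary. Suppose every tangent cone at infinity
is $P_++P_-$, where $P_+\cap P_-=\{0\}$. Then $Z$ is a pair of disjoint
affine planes, or a conic
$\{c+\Ree(v_+z+v_-z^{-1}):z\in\C^*\}$, where $\Ree(v_\pm z)$ parametrize
$P_\pm$ conformally.
\end{lemma}

\begin{proof}
By Allard's theorem, $Z$ has two graphical ends with slope tending to zero.
Each is conformally the exterior of a disc, and its position vector is
harmonic with growth $|z|^{1+o(1)}$. The position vector is therefore
$\Ree(vz)+c\log|z|+c'+O(|z|^{-1})$. Let $\omega$ be the K\"ahler form on
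$P_+\oplus P_-$ given by Morgan's theorem. The cone over the curve $|z|=r$
with vertex $c\log r+c'$ has area $\int\omega+O(r^{-2})$. Using these two
cones as a competitor and letting $r\to\infty$, we see that $\omega$
calibrates $Z$. So the components of $Z$ are complex curves in translates
of $P_+\oplus P_-$. By their area growth they are algebraic of total degree
two.
\end{proof}

\subsection{Maps from cylinders}

Write $z=e^{t+i\theta}$. On domains in the $z$-plane, $\nabla$ and $\Delta$
refer to the cylinder metric $dt^2+d\theta^2$. Let $\av f$ be the mean of
$f$ over $\theta$, and let $f^\circ=f-\av f$. The mean satisfies
$\av f''=\av{\Delta f}$. On $t_0\le t\le t_1$, with $t_1-t_0\ge1$, Fourier
expansion and local elliptic estimates give
\begin{equation}\label{eqn:linear}
\begin{split}
|f^\circ|+|\nabla f^\circ|\le C_0\Bigl(
&e^{t-t_1}\|f^\circ(t_1)\|_{C^2}+e^{t_0-t}\|f^\circ(t_0)\|_{C^2}\\
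&+\int_{t_0}^{t_1}e^{-|t-t'|}\sup_{|t''-t'|\le1}|\Delta f|\,dt'\Bigr).
\end{split}
\end{equation}
Throughout, $C_0$ denotes an absolute constant. We need two pairings on the
circles $t=\mathrm{const}$:
\[
\W(f,g)=\av{f\cdot g_t-g\cdot f_t},\qquad
\Hh(f,g)=\av{f_t\cdot g_t-f_\theta\cdot g_\theta}.
\]
Note that $\partial_t\W(f,g)=\av{f\cdot\Delta g-g\cdot\Delta f}$. The dot
product is extended complex bilinearly.

If $u$ is a conformal parametrization of a surface in $S$ with mean
curvature $H$, its area is $\pi\int\av{|\nabla u|^2}\,dt$, and
\begin{equation}\label{eqn:tension}
\Hh(u,u)=0,\qquad \Delta u+|\nabla u|^2u=\tau:=\tfrac12|\nabla u|^2H.
\end{equation}
Let $U$ be a conformal harmonic map from a disc to $S$, with $y=U(0)$ and
$v=2\partial_zU(0)$. Then $v\cdot v=v\cdot y=0$. With $l=\Ree(vz)$, we have
$|\nabla l|^2=2|l|^2=|v|^2|z|^2$, and comparing coefficients in
(\ref{eqn:tension}) gives
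\begin{equation}\label{eqn:taylor}
U-y=l+k_2-\tfrac14|v|^2|z|^2y+k_3+O(|z|^4).
\end{equation}
Here $k_2$ is a harmonic quadratic polynomial with values in $y^\perp$. The
term $k_3$ is cubic, and its part of frequency one in $\theta$ is
$-\frac18|v|^2|z|^2l$ plus a multiple of $y$.

\subsection{The finite-dimensional reduction}\label{sect:reduction}

The immersion $F$ is minimal, hence analytic in isothermal coordinates. Let
$\mathcal P\subset\Sigma$ be the set of preimages of the double points. For
a small normal field $V$, put $F_V=(F+V)/\sqrt{1+|V|^2}$, and let
$\mathcal M(V)$ be the $L^2(\Sigma)$-gradient of the area of $F_V$. Choose
a basis $\varphi_j$ of the Jacobi fields. Choose also a smooth function
$\chi\ge0$ which vanishes near $\mathcal P$ but not identically on any
component of $\Sigma$. By unique continuation, the matrix
$\int\chi\,\varphi_j\cdot\varphi_k$ is positive definite. Therefore
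\[
(V,c)\longmapsto
\Bigl(\mathcal M(V)-\chi\sum c_j\varphi_j,\ s(V)\Bigr),
\qquad s_j(V)=\int\chi\,V\cdot\varphi_j,
\]
is an analytic local diffeomorphism at $0$, with $V\in C^{2,1/2}$ and first
component in $C^{1/2}$. Let $(V_s,c(s))$ be the preimage of $(0,s)$, and
let $\Lambda_s$ be the surface parametrized by $F_{V_s}$. For small $V$ and
$s=s(V)$,
\begin{equation}\label{eqn:LS}
\|V-V_s\|_{C^{2,1/2}}+|c(s)|\le C\|\mathcal M(V)\|_{C^{1/2}}.
\end{equation}
The function $G(s)=|\Lambda_s|-|\Lambda|$ is analytic, and
$dG=c(s)\cdot ds$. Fix $s_0$ so small that $G$ vanishes at all its critical
points in $|s|\le s_0$.

Near $\mathcal P$ the surfaces $\Lambda_s$ are minimal, and $V_s$ is
jointly analytic in $s$ and the point of $\Sigma$. Indeed, its holomorphic
extension in $s$ solves $\mathcal M(V)-\Delta_sV=0$. This is an analytic
elliptic system in all the variables, to which \cite{Morrey} applies.
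Gauss's construction of isothermal coordinates then gives, for
$p\in\mathcal P$, a conformal chart $\iota_{s,p}:\{|\omega|<2\}\to\Lambda_s$
of the sheet near $p$. It is jointly analytic in $(s,\omega)$, satisfies
$\iota_{0,p}(0)=F(p)$, and avoids the part of $\Lambda_s$ over $\spt\chi$.
We decrease $s_0$ if necessary.

Let $\mathcal X$ be the compact set of parameters
$\sx=(s,(\omega_p^0,\omega_p^1)_{p\in\mathcal P})$ with $|s|\le s_0$ and
$|\omega_p^0|,|\omega_p^1|\le1$. Define
\[
y_p=\iota_{s,p}(\omega_p^0),\qquad
v_p=2\omega_p^1\,\partial_\omega\iota_{s,p}(\omega_p^0).
\]
These are the data $y,v$ in (\ref{eqn:taylor}) for the disc
$\iota_{s,p}(\omega_p^0+\omega_p^1z+\cdots)$. At a double point whose
preimages are labelled by $\pm$, put
\begin{equation}\label{eqn:Q}
\beta=y_+-y_-\in\R^n,\qquad \alpha=\Ree(v_+\cdot v_-).
\end{equation}
The functions $G,\beta,\alpha$ are analytic on a neighbourhood of
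$\mathcal X$.

\section{Neck extraction and the comparison surface}\label{sect:necks}

In this section and the next we consider a sequence $T=T_i$ of integral
three-currents without boundary in $B_8$, converging to $\mathbf C_0$. We
assume that $T_i$ is area-minimizing in a submanifold $N_i\ni0$ with second
fundamental form $A_{N_i}$, and that for some numbers $0<E=E_i\to0$,
\begin{equation}\label{eqn:setting}
\int_{B_4\setminus B_{1/4}}|x^\perp|^2\,d\|T\|\le E,\qquad
\|A_{N_i}\|_{C^k}\le C_kE\quad\text{for all }k.
\end{equation}
In particular, the mean curvature of $T$ in $\R^n$ satisfies $|H_T|\le CE$.

We suppress $i$, take it large, and pass to subsequences freely. Constants
may depend on the subsequence but not on $i$. The notation $r\ll r'$ means
$r/r'\to0$.

\subsection{A good radial slice}

By the weak-type maximal inequality, there is $R\in(1,2)$ such that the
integral of $|x^\perp|^2$ over $\{||x|-R|<r\}$ is at most $CEr$ for every
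$r<1/2$. Rescale $T$ so that $R=1$. Then
\begin{equation}\label{eqn:good}
r^{-3}\int_{B_r(q)}|x^\perp|^2\,d\|T\|\le CEr^{-2}
\qquad(q\in S,\ r<1/4).
\end{equation}
Put $\Gamma=\spt T\cap S$ and $\rho_1=E^{1/2}\log(1/E)$. Let $\rho_*$ be a
cutoff scale with $\rho_1\le\rho_*\to0$. It will be specified in
Subsection~\ref{sect:comparison}.

\begin{lemma}\label{lem:H}
Suppose $q\in S$, $\rho_*\le r<1/8$, and $(T-q)/r$ converges smoothly with
multiplicity one in $B_2$. Then $\Gamma$ is smooth in $B_r(q)$, and its
mean curvature in $S$ satisfies $|H|+r|\nabla H|\le C\rho_*r^{-2}$.
\end{lemma}

\begin{proof}
The field $x^\perp$ is the normal velocity of dilations. It therefore
solves the Jacobi equation with right-hand side
$-H_T-\nabla^\perp_{x^\top}H_T$. Since $H_T$ is a trace of $A_{N_i}$, the
$k$th derivative of this term is at most $CEr^{-1-k}$. Interior estimates
and (\ref{eqn:good}) give $r^k|\nabla^kx^\perp|\le CE^{1/2}/r$ for
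$k\le2$. In particular $T$ is transverse to $S$.

Let $A$ be the second fundamental form of $T$, and let
$\nu=x^\top/|x^\top|$. Since $\nabla^\perp_\nu x^\perp=-A(\nu,x^\top)$,
the trace of $A$ over $\Gamma$ is
$B=H_T+|x^\top|^{-1}\nabla_\nu^\perp x^\perp$, and
\[
H=B+2x-(2+x^\perp\cdot B)\,|x^\top|^{-2}x^\top.
\]
The bounds follow because $x^\top=x-x^\perp$ and
$|x^\top|^2=1-|x^\perp|^2$.
\end{proof}

\subsection{The scales above the stopping radius}

Fix a double point $p\in S$ with tangent planes $P_\pm$. Fix a small $r_0$
such that $\Lambda\cap B_{2r_0}(p)$ consists of two nearly flat discs
meeting only at $p$. For $q\in S\cap\overline B_{r_0}(p)$, the density
ratio
\[
\Theta(q,r)=e^{r\sup|H_T|}\,\frac{\|T\|(\overline B_r(q))}{\frac43\pi r^3}
\]
increases with $r$. Let $\sigma^0$ be the infimum of those $r$ for which
$\Theta(q,r)\ge3/2$ at some such $q$. Define the \emph{stopping radius}
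$\sigma=\max\{\sigma^0,\rho_*\}$, and choose $q$ with
$\Theta(q,\sigma)\ge3/2$. The cone $\mathbf C_0$ has density two at $p$ and
at most one at the other points in question. Hence $\sigma\to0$, $q\to p$,
and $\limsup\Theta(q,r)\le2$ whenever $r\to0$.

For $\rho_*\le r\to0$, the currents $(T-q)/r$ subconverge to a minimizer in
$\R^n$. By (\ref{eqn:good}), the vector $p$ is tangent to the limit almost
everywhere. The limit is therefore $\R p\times Z$, with $Z$ a
two-dimensional minimizer orthogonal to $p$. We call $Z$ the \emph{limit at
scale $r$}. Near smooth multiplicity-one points of $Z$, Allard's theorem
shows that $(\Gamma-q)/r$ converges smoothly to $Z$, and Lemma~\ref{lem:H}
applies.

The limit at scale $\sigma$ has integer density at infinity in $[3/2,2]$,
so this density is two. By monotonicity, each limit at a scale
$\sigma\ll r\ll1$ is a cone of density two, that is, a sum of two planes.
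We now show that these planes cannot drift.

\begin{lemma}\label{lem:annulus}
Let $A\subset\Gamma$ be an annulus, and let $z:A\to\C^*$ be a conformal
embedding with inverse $u$. Let $\rho_*\ll r\le r'\ll1$. Suppose that for
every sequence $\varrho\in[r,r']$, the surfaces $(A-q)/\varrho$ subconverge
to a plane through $0$, smoothly and with multiplicity one on compact
subsets of $\R^n\setminus\{0\}$. Suppose also that $z$ winds once along
$A\cap\partial B_\varrho(q)$, with the smaller values of $|z|$ on the inner
side. Then there are vectors $v=v_i\in\C^n$ such that
\[
u-q=\Ree(vz)+o(|vz|)\qquad\text{where }r\le|u-q|\le r',
\]
and the same holds for the derivatives in $t,\theta$. In particular, the
limiting planes at scales $r$ and $r'$ coincide.
\end{lemma}

\begin{proof}
At any scale $\varrho$, divide $z$ by its value at a point of
$A\cap\partial B_\varrho(q)$. By Koebe's theorem, the resulting maps
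subconverge to an injective conformal map from the punctured limit plane to
$\C^*$. The winding assumption makes this map linear. So the expansion
holds near each circle $|z|=e^t$, with $v$ replaced by
\[
v(t)=\av{z^{-1}(u_t-iu_\theta)}.
\]
Put $\varrho(t)=e^t|v(t)|$. Integration by parts in $\theta$ gives
$v'=\av{z^{-1}\Delta u}$. By (\ref{eqn:tension}) and Lemma~\ref{lem:H},
$|\Delta u|\le C(\varrho^2+\rho_*)$, so
\[
|v'|\le C(\varrho+\rho_*/\varrho)\,|v|.
\]
It follows that $(\log\varrho)'=1+o(1)$. The integral of $|v'|/|v|$ over
the whole range is then at most $C(r'+\rho_*/r)$, which tends to zero.
\end{proof}

\begin{lemma}\label{lem:nodrift}
Every limit at a scale $\sigma\ll r\ll1$ equals $P_++P_-$.
\end{lemma}

\begin{proof}
Let $D(\varrho)$ be the flat distance in $B_1$ between $(T-q)/\varrho$ and
$\R p\times(P_++P_-)$. Suppose $D(r)>\eta>0$, where we may take $\eta$
small. If $r'\to0$ slowly enough, then $r\ll r'$ and $D(r')\to0$. Replace
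$r$ by the largest scale below $r'$ at which $D=\eta$. All limits at scales
in $[r,r']$ are now pairs of planes close to $P_++P_-$, so they are
transverse and have multiplicity one. For $K\to\infty$ slowly,
$\Gamma\cap\{r/K<|x-q|<Kr'\}$ thus consists of two annuli. Uniformize them
and apply Lemma~\ref{lem:annulus}. This gives $D(r)\to0$, a contradiction.
\end{proof}

\subsection{Conformal collars}

If $\sigma>\rho_*$, then $\Theta(q',\sigma/2)<3/2$ for all nearby
$q'\in S$. The limit $Z$ at scale $\sigma$ then has density one at every
point, so it is smooth. By Lemma~\ref{lem:nodrift} and a diagonal argument,
its tangent cones at infinity are all $P_++P_-$. Hence
Lemma~\ref{lem:conic} applies. We say that there is a \emph{neck} at $p$ if
$\sigma>\rho_*$ and $Z$ is a conic. In all other cases we call $p$
\emph{cut}.

\begin{proposition}\label{prop:collars}
Let $\lambda>0$. There is a compact surface $\Gamma^*\subset\Gamma$, and
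for each point of $\mathcal P$ a conformal embedding
$u:\{b\le|z|\le6\}\to\Gamma^*$, called a \emph{collar}, with $b\to0$ and
the following properties.
\begin{enumerate}
\item[(a)] On $0<|z|\le6$, the collar converges smoothly to a conformal
embedding $U^\infty$ of the disc into the image of $\{|\omega|<1/2\}$ under
the corresponding chart $\iota_0$, with $U^\infty(0)$ the double point.
After removing the parts $|z|<1/2$, the surface $\Gamma^*$ is a normal
graph over $\Lambda$ tending smoothly to zero, on which
$|H|+|\nabla H|\le C\rho_*$.
\item[(b)] On each collar, $|\nabla u|\le\lambda|z|$,
$|\nabla^2u|\le C|z|$ and $|\tau|\le C\rho_*$.
\item[(c)] At a cut point, both collars have
$b\asymp\rho_*\log(1/\rho_*)$. At a neck, the two collars are the halves
$|z|\ge b$ and $|w|\ge b$ of one conformal annulus $\{zw=a\}$, where
$a=b^2\asymp\sigma^2$.
\item[(d)] $3\|T\|(B_1)\le|\Gamma^*|+C\rho_*^2\log^2(1/\rho_*)$.
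\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choose conformal coordinates.}
Put $\ell=\log(1/\rho_*)$. Away from the double points, $T$ converges
smoothly. Near $p$, Lemma~\ref{lem:nodrift} leaves three cases.

At a neck, $\Gamma\cap B_{r_0}(p)$ is an annulus. We identify it
conformally with $\{zw=a,\ |z|,|w|<1\}$, where $a>0$, and put $b=\sqrt a$.
If $\sigma>\rho_*$ and $Z$ is a pair of planes, then
$\Gamma\cap B_{r_0}(p)$ consists of two discs. We uniformize each with
$z=0$ at a point closest to $q$. If $\sigma=\rho_*$, we uniformize the two
annuli forming $\Gamma\cap B_{r_0}(p)\setminus B_{\rho_*\sqrt\ell}(q)$,
with $|z|=1$ on the outer boundaries. In the last two cases we put
$b=\rho_*\ell$. We obtain $\Gamma^*$ by discarding the part of $\Gamma$
inside the circles $|z|=b$ at the cut points.

\smallskip\noindent\emph{Step 2: estimate the collars.}
Each coordinate $z$ is bounded, injective, and has modulus one on the outer
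boundary. It therefore converges to a conformal diffeomorphism from the
punctured sheet of $\Lambda\cap B_{r_0}(p)$ to the punctured unit disc.
Apply Lemma~\ref{lem:annulus} with $r'\to0$ so slowly that this convergence
holds down to scale $r'$. The vector $v$ then has a nonzero limit. Thus
$|u-q|\asymp|z|$ and $|\nabla u|+|\nabla^2u|\le C|z|$ at all points of the
collars with $|u-q|\gg\sigma$.

Suppose $\sigma>\rho_*$. At scale $\sigma$, a multiple of $z$ converges to
an injective conformal map from the conic to $\C^*$, or from an affine
plane to $\C$. Such a map is the standard parameter up to a factor.
Comparison at the scale $K\sigma$, with $K\to\infty$ slowly, shows that
this multiple is comparable to $z/\sigma$. So the derivative bounds persist
on the rest of the collar. At a neck the same holds for $w$, and hence
$a\asymp\sigma^2$.

Lemma~\ref{lem:H} now gives $|\tau|\le C\rho_*$ and the bound for $H$ in
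(a). Finally, multiply $z$ and $w$ by a large constant and restrict to
$|z|,|w|\le6$. This yields the constant $\lambda$ in (b) and the inclusion
in (a).

\smallskip\noindent\emph{Step 3: compare mass and area.}
At each point with $\sigma=\rho_*$, the discarded set lies in
$B_{Cb}(q)$. Let $\chi_1$ be a cutoff function equal to one on these balls,
supported in the doubled balls, with $|D\chi_1|\le C/b$. Then
\[
3\|T\|(B_1)=\int_{B_1}\operatorname{div}_T(\chi_1x)\,d\|T\|
+\int_{B_1}\operatorname{div}_T((1-\chi_1)x)\,d\|T\|.
\]
The first integral is at most $Cb^2$ by monotonicity. The current is smooth
and transverse to $S$ wherever $\chi_1\ne1$ on $S$. By the first variation
formula, the second integral is at most
$\int_\Gamma(1-\chi_1)+CE$. The smooth discs discarded at the other cut
points have area at most $Cb^2$. This proves (d).
\end{proof}

\subsection{The comparison surface}\label{sect:comparison}

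We first specify $\rho_*$. Run the construction with $\rho_*=\rho_1$, and
let $\rho$ be the largest stopping radius of a neck, or $\rho=0$ if there
is none. From now on take
\[
\rho_*=\max\{\rho_1,\rho^5\}.
\]
With this choice, smaller necks may become cut points. No new neck appears,
and the largest one remains. At each neck define the \emph{flux}
$\phi=\av{u_t}$, evaluated on the middle circle $|z|=|w|=b$. Set
\[
\gamma=\max_{\text{necks}}(a+|\phi|),\qquad \delta=\gamma+\rho_*^{1/2},
\]
with $\gamma=0$ if there is no neck. Then
$C^{-1}\rho^2\le\gamma\le C\rho$, and
$\rho_*^{1/2}\le\delta\le C\rho_*^{1/5}$. In particular, every collar has
length at most $C\log(1/\delta)$ in the variable $t$.

\begin{notation}
From here to the end of Section~\ref{sect:area}, $f=O(g)$ means
$|f|\le Cg\log^C(1/\delta)$. We write $f=O_1(g)$ if this holds for
$|f|+|\nabla f|$. Thus $\tau=O(\delta^2)$ on all collars, $b=O(\delta^2)$
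at cut points, and $a=b^2\le\delta$ at necks. Integration in $t$ along a
collar preserves any bound of the form $O(\delta^k)$.
\end{notation}

\begin{lemma}\label{lem:onesided}
Fix $\lambda$ sufficiently small. Let $u$ be a collar and
$1\le r_1\le6$. Let $U$ be harmonic maps from $\{|z|\le r_1\}$ to $S$
converging smoothly to $U^\infty$. Suppose $\psi=u-U$ has $C^2$ norm
$O(\delta)$ on the circle $|z|=r_1$. Then, on $b\le|z|\le r_1$,
\[
\psi=O_1(\delta+b^2/|z|),\qquad \av\psi=O_1(\delta).
\]
\end{lemma}

\begin{proof}
We have $|\nabla U|\le2\lambda|z|$ and
\begin{equation}\label{eqn:psi}
\Delta\psi=-(|\nabla u|^2-|\nabla U|^2)\,u-|\nabla U|^2\psi+\tau.
\end{equation}
On $|z|=b$ we have $\|\psi^\circ\|_{C^2}\le Cb$. We also have
$\av\psi'=O(\delta)$ there, because $|\av U'|\le Cb^2$ and $\av u'$ is
either $\pm\phi$ or $O(b)=O(\delta^2)$.

Choose $D=O(\delta)$ which bounds this derivative, the outer boundary data,
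and $(b^2+\sup|\tau|)\log(6/b)$. Let $M$ be the maximum of
$|\nabla\psi|/(D+b^2/|z|)$. Integrating from the outer circle gives
$|z||\psi|\le C_0(1+M)(D+b^2)$. Hence (\ref{eqn:psi}) gives
\[
|\Delta\psi|\le C_0\lambda(1+M)(D|z|+b^2)+|\tau|.
\]
Both the supremum and the $t$-integral of the right-hand side are at most
$C_0\lambda(1+M)D+C_0D$. By (\ref{eqn:linear}) and the equation for
$\av\psi$, we get $M\le C+C_0\lambda(1+M)$. So $M\le C$ if $\lambda$ is
small. The equation for the mean now gives $|\av\psi'|\le CD$, and
integration completes the proof.
\end{proof}

Let $\Gamma^o$ be $\Gamma^*$ with the parts $|z|<1$ of the collars removed.
It is the graph of a normal field $V$ over a domain in $\Sigma$ containing
$\spt\chi$. Put $s=s(V)$.

\begin{proposition}\label{prop:comparison}
We have $\|V-V_s\|_{C^2}+|c(s)|=O(\delta)$. For each collar there is a
holomorphic function $\omega$ on $\{|z|\le3\}$ such that
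$U=\iota_s\circ\omega$ converges smoothly to $U^\infty$ and
\[
\|u-U\|_{C^2(1\le|z|\le3)}=O(\delta).
\]
\end{proposition}

\begin{proof}
Since $U^\infty$ has small gradient, its Dirichlet Jacobi operator is
invertible. The implicit function theorem gives harmonic maps
$\widetilde U\to U^\infty$ on $|z|\le6$ which agree with $u$ on the
boundary. By Lemma~\ref{lem:onesided} and Schauder estimates,
$u-\widetilde U$ is $O(\delta)$ in $C^{2,1/2}$ on $3/4\le|z|\le5$.

The Hopf differential $\widetilde U_z\cdot\widetilde U_z$ is holomorphic.
It is $O(\delta)$ on $|z|=5$, because $u$ is conformal. It is therefore
$O(\delta)$ with all derivatives on $|z|\le4$. So the immersed disc
$\widetilde U$ has mean curvature $O(\delta)$ in $C^{1/2}$ there.

Join $\widetilde U$ to $u$ by a cutoff function on $4\le|z|\le5$,
projecting to $S$. Doing this on every collar gives a normal graph
$\widetilde V\to0$ over all of $\Sigma$, with
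$\|\mathcal M(\widetilde V)\|_{C^{1/2}}=O(\delta)$ and
$s(\widetilde V)=s$. The first assertion follows from (\ref{eqn:LS}).

Transport $\widetilde U$ from the graph of $\widetilde V$ to that of $V_s$
over the same points of $\Sigma$. On $|z|\le4$ this changes it by
$O(\delta)$ in $C^{2,1/2}$. Write the new map as
$\iota_s\circ\widehat\omega$. Its Hopf differential is $O(\delta)$, so
$\bar\partial\widehat\omega=O(\delta)$ in $C^{1,1/2}$. Subtracting the
Cauchy transform of $\bar\partial\widehat\omega$ from $\widehat\omega$
gives the required $\omega$.
\end{proof}

We fix these discs $U$, which are conformal and harmonic, and write
$\psi=u-U$. Lemma~\ref{lem:onesided} applies to them. Together with $s$,
the values $\omega(0)$ and $\omega'(0)$ define a point $\sx\in\mathcal X$.
From now on $y_\pm,v_\pm,\beta,\alpha$ are evaluated at $\sx$.

\subsection{Estimates on a neck}

On a neck, regard $U_+$ as a function of $z$ and $U_-$ as a function of
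$w=a/z$. Use $t=\log|z|$ on the whole annulus. Put
\[
X_\pm=U_\pm-y_\pm,\qquad l_+=\Ree(v_+z),\qquad l_-=\Ree(v_-w),\qquad
\zeta=u-y_+-X_+-X_-,
\]
and let $\Pi$ be the orthogonal projection onto $y_+^\perp$. Direct
calculation gives
\begin{equation}\label{eqn:ll}
l_+\cdot l_-=\tfrac12a\alpha+\tfrac12a\Ree(e^{2i\theta}v_+\cdot\bar v_-).
\end{equation}
Also, $\nabla l_+\cdot\nabla l_-$ has size $O(a)$ and pure frequency two.

\begin{proposition}\label{prop:neck}
We have $\beta=O(\delta)$. On $|z|,|w|\le1$,
\begin{equation}\label{eqn:zeta}
\zeta=\zeta_0-(l_+\cdot l_-)y_++\zeta_1,
\end{equation}
where $\zeta_0=\Pi\av\zeta=O_1(\delta)$ and
$\zeta_1=O_1(\delta|z|+\delta|w|+\delta^2)$. Moreover,
\begin{equation}\label{eqn:hopf}
2a\alpha=|\Pi\phi|^2+O(a\delta+\delta^3).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the components orthogonal to $y_+$.}
On the middle circle, $\av u=y_\pm+\av{X_\pm}+\av{\psi_\pm}$ and
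$\av{X_\pm}=O(a)$. So $\beta=O(\delta)$ by Lemma~\ref{lem:onesided}. On the
half $|z|\ge b$ we have $\zeta=\psi_+-X_-$, and on the other half
$\zeta=\psi_--X_+-\beta$. Hence
\[
\av\zeta=O_1(\delta),\qquad \zeta=O_1(\delta+\min\{|z|,|w|\}).
\]
On $|z|\ge b$, equation (\ref{eqn:psi}) gives
\[
\Delta\zeta=-(|\nabla u|^2-|\nabla U_+|^2)u-|\nabla U_+|^2\psi_+
+|\nabla U_-|^2U_-+\tau.
\]
Here $|\nabla u|^2-|\nabla U_+|^2=O(\delta|z|+a)$,
$\Pi u=O(|z|+\delta)$ and $\Pi U_-=O(|w|+\delta)$. Using
$|z||w|=a\le\delta$ and $|w|\le|z|$, we find
$\Delta\Pi\zeta=O(\delta|z|+\delta^2)$. The other half is treated in the
same way. At both ends $\zeta$ has $C^2$ norm $O(\delta)$. So
(\ref{eqn:linear}) gives
$\Pi\zeta^\circ=O_1(\delta|z|+\delta|w|+\delta^2)$.

\smallskip\noindent\emph{Step 2: the component along $y_+$.}
The constraints $|u|=|U_\pm|=1$ give
\[
y_+\cdot\zeta=-X_+\cdot X_--\beta\cdot X_--(X_++X_-)\cdot\zeta
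-\tfrac12|\zeta|^2.
\]
By Step~1 the right-hand side is $O_1(\delta)$, so $\zeta=O_1(\delta)$.
Insert this bound back into the identity, and use
$X_+\cdot X_-=l_+\cdot l_-+O_1(a|z|+a|w|)$. This proves (\ref{eqn:zeta}).

\smallskip\noindent\emph{Step 3: use conformality.}
Work on the middle circle, where $\zeta_1=O_1(\delta b+\delta^2)$. By
(\ref{eqn:taylor}), $\av{X_\pm}'=\mp\frac12a|v_\pm|^2y_\pm+O(a^2)$.
Therefore
\begin{equation}\label{eqn:phi}
\Pi\phi=\zeta_0'+O(a\delta),\qquad |y_+\cdot\phi|\le Ca+O(\delta^{3/2}).
\end{equation}
The function $\zeta_0$ depends only on $t$ and is orthogonal to $y_+$,
while $\Pi\av{\zeta_1}=0$. So $\zeta_0$ has no cross terms in
$\Hh(\zeta,\zeta)$, and (\ref{eqn:ll}) gives
\begin{equation}\label{eqn:Hzeta}
\Hh(\zeta,\zeta)=|\Pi\phi|^2-\tfrac12a^2|v_+\cdot\bar v_-|^2
+O(a\delta^{3/2}+\delta^4).
\end{equation}
Since $u$ and $U_\pm$ are conformal,
\begin{equation}\label{eqn:conformal}
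0=\Hh(u,u)=2\Hh(X_+,X_-)+2\Hh(X_++X_-,\zeta)+\Hh(\zeta,\zeta).
\end{equation}
The first term is $-4\av{l_+\cdot l_-}+O(a^2)=-2a\alpha+O(a^2)$. In the
second, $l_\pm$ pairs only with $\zeta_1$, and $X_\pm-l_\pm=O_1(a)$. So the
second term is $O(a\delta+b\delta^2)$. As $b\delta^2\le a\delta+\delta^3$,
we obtain (\ref{eqn:hopf}).
\end{proof}

We record two consequences on the half $|z|\ge b$, where
$|w|^2\le a\le\delta$:
\begin{equation}\label{eqn:half}
\begin{gathered}
\psi_+=X_-+\zeta=l_-+O_1(\delta),\\
|\nabla u|^2-|\nabla U_+|^2
=2\nabla l_+\cdot\nabla l_-+|\nabla l_-|^2+O(\delta|z|+\delta^2).
\end{gathered}
\end{equation}
The analogous formulas hold on the other half.

\section{The area of the slice}\label{sect:area}

We compute $|\Gamma^*|$ with error $O(\delta^{5/2})$ and $dG$ with error
$O(\delta^2)$. The \L{}ojasiewicz estimate follows by combining the two
formulas.

\subsection{The exterior region}

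Fix a unit vector $\dot\sx$ in the parameter space, with $s$-component
$\dot s$, and vary $\sx$ to $\sx+\varsigma\dot\sx$. Let
$s^\varsigma=s+\varsigma\dot s$. On each collar put
\[
U^\varsigma=\iota_{s^\varsigma}\circ
\bigl(\omega+\varsigma(\dot\omega^0+\dot\omega^1z)\bigr),\qquad
h=\partial_\varsigma U^\varsigma|_{\varsigma=0}.
\]
The field $h$ is bounded with all derivatives on $|z|\le2$. It satisfies
$h=\dot y+\Ree(\dot vz)+O(|z|^2)$ and
\begin{equation}\label{eqn:jacobi}
h\cdot U=0,\qquad \Delta h=-|\nabla U|^2h-2(\nabla U\cdot\nabla h)U.
\end{equation}

Define $f^\varsigma:\Gamma^o\to\Lambda_{s^\varsigma}$ as follows. On
$1\le|z|\le2$ let $f^\varsigma=U^\varsigma$. Outside the parts $|z|<3$ of
the collars, let $f^\varsigma$ send the graph of $V$ to the graph of
$V_{s^\varsigma}$ over the same point of $\Sigma$. In between, interpolate
in the chart $\iota_{s^\varsigma}$. Then $f^\varsigma$ and the unit discs
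of the maps $U^\varsigma$ together parametrize $\Lambda_{s^\varsigma}$
once. Write $u$ also for the inclusion of $\Gamma^o$. By
Proposition~\ref{prop:comparison}, $\|u-f^0\|_{C^2}=O(\delta)$.

\begin{lemma}\label{lem:exterior}
Let $\mathcal A$ denote the area of a map defined on $\Gamma^o$. With sums
over all collars, evaluated at $|z|=1$,
\begin{align}
\mathcal A(u)-\mathcal A(f^0)&=\pi\sum\W(U,u)+O(\delta^3),
\label{eqn:extarea}\\
dG(\dot s)&=-2\pi\sum\W(h,\psi)+O(\delta^2).\label{eqn:extflux}
\end{align}
\end{lemma}

\begin{proof}
Call a function of $\varsigma$ \emph{negligible} if at $\varsigma=0$ its
value is $O(\delta^3)$ and its derivative is $O(\delta^2)$. Write
$f=f^\varsigma$. The error in the trapezoid rule is cubic, so
\[
\mathcal A(u)-\mathcal A(f)
=\tfrac12\bigl(\mathcal A'(u)+\mathcal A'(f)\bigr)[u-f]
+\text{negligible terms},
\]
where $\mathcal A$ is differentiated as a functional on maps into $\R^n$.
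Both $u$ and $f$ take values in $S$ and are conformal near the boundary.
For such a map,
\[
\mathcal A'(f)[Y]=\int(2f-H_f)\cdot Y\,dA_f-2\pi\sum\av{f_t\cdot Y}.
\]

The terms containing $2u$ and $2f$ contribute
$\frac12\int|u-f|^2(dA_u-dA_f)$, which is negligible. So is the term with
$H_u$, since $H_u=O(\delta^2)$. The boundary terms contribute
\[
-\pi\sum\av{(u_t+U^\varsigma_t)\cdot(u-U^\varsigma)}
=\pi\sum\W(U^\varsigma,u).
\]
Finally, $H_f$ is supported over $\spt\chi$ and is bounded by
$C|c(s^\varsigma)|$. Expanding $u-f$ to first order in
$V-V_{s^\varsigma}$ shows that, up to negligible terms,
\[
-\int H_f\cdot(u-f)\,dA_f
=\int\mathcal M(V_{s^\varsigma})\cdot(V-V_{s^\varsigma})
=c(s^\varsigma)\cdot(s-s^\varsigma).
\]
Altogether,
\[
\mathcal A(u)-\mathcal A(f^\varsigma)
=\pi\sum\W(U^\varsigma,u)-\tfrac12\varsigma\,c(s^\varsigma)\cdot\dot s
+\text{negligible terms}.
\]
At $\varsigma=0$ this is (\ref{eqn:extarea}).

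Now differentiate at $\varsigma=0$. The area of each unit disc changes at
the rate $2\pi\av{U_t\cdot h}=\pi\W(h,U)$. So
$\mathcal A(f^\varsigma)$ has derivative $dG(\dot s)-\pi\sum\W(h,U)$.
Since $c(s)\cdot\dot s=dG(\dot s)$, we obtain (\ref{eqn:extflux}).
\end{proof}

\subsection{The area expansion}

At each neck define
\[
\mathfrak g=\tfrac12|\Pi\phi|^2
+\tfrac14a^2\bigl(|v_+|^2|v_-|^2-|v_+\cdot\bar v_-|^2\bigr).
\]
The vectors $v_\pm$ converge to nonzero vectors whose real and imaginary
parts span the distinct planes $P_\pm$. The Cauchy--Schwarz inequality is
strict for these limits. Together with (\ref{eqn:phi}), this gives
\begin{equation}\label{eqn:gain}
\mathfrak g\ge c(a+|\phi|)^2-O(\delta^3),\qquad c>0.
\end{equation}

\begin{proposition}[Area expansion]\label{prop:area}
We have
\[
|\Gamma^*|-|\Lambda_s|
=\pi\sum_{\text{necks}}(\phi\cdot\beta-a\alpha-\mathfrak g)+O(\delta^{5/2}).
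\]
\end{proposition}

\begin{proof}
\emph{Step 1: move the boundary terms to the inner circles.}
On a collar, (\ref{eqn:tension}) and the identities
$u\cdot U=1-\frac12|\psi|^2$ and $u\cdot\tau=0$ give
\[
\av{|\nabla u|^2-|\nabla U|^2}
=-\partial_t\W(U,u)
+\tfrac12\av{|\psi|^2(|\nabla u|^2-|\nabla U|^2)}-\av{\psi\cdot\tau}.
\]
The last term is $O(\delta^{5/2})$. Integrate over $b\le|z|\le1$. On
$|z|\le b$, integrate the same identity with the pair $(u,U)$ replaced by
$(U,y)$. The terms at $|z|=1$ cancel those in (\ref{eqn:extarea}), leaving
\begin{equation}\label{eqn:inner}
|\Gamma^*|-|\Lambda_s|
=\pi\sum_{\text{collars}}\bigl(\W(U,u-y)|_{|z|=b}+I-J\bigr)+O(\delta^{5/2}),
\end{equation}
where
\[
I=\tfrac12\int_{\log b}^0\av{|\psi|^2(|\nabla u|^2-|\nabla U|^2)}\,dt,
\qquad
J=\tfrac12\int_{-\infty}^{\log b}\av{|U-y|^2|\nabla U|^2}\,dt.
\]

At a cut point, $I$ and $J$ are $O(\delta^3)$ by
Lemma~\ref{lem:onesided}. So is
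$\W(U,u-y)=-\av{\psi\cdot u_t+(u-y)\cdot U_t}$, because $b=O(\delta^2)$.

At a neck, substitute (\ref{eqn:half}) into $I_+$. The function $|l_-|^2$
is independent of $\theta$, so it is orthogonal to
$\nabla l_+\cdot\nabla l_-$. Hence $I_+$ and $J_-$ both equal
$\frac12\int_{|w|\le b}\av{|l_-|^2|\nabla l_-|^2}\,dt+O(\delta^{5/2})$.
They cancel in (\ref{eqn:inner}), as do $I_-$ and $J_+$.

\smallskip\noindent\emph{Step 2: eliminate $\zeta$.}
The coordinate $\log|w|$ runs opposite to $t$. So the remaining
contribution of a neck is $\pi B$, where on the middle circle
\begin{align*}
B&=\W(U_+,u-y_+)-\W(U_-,u-y_-)\\
&=\phi\cdot\beta+2\W(X_+,X_-)+\W(X_+-X_-,\zeta)-\W(X_-,\beta).
\end{align*}
The last term is $O(\delta^3)$, since $|\beta\cdot y_-|=\frac12|\beta|^2$.
We claim that
\begin{equation}\label{eqn:WH}
\W(X_+-X_-,\zeta)=\Hh(X_++X_-,\zeta)+O(\delta^{5/2}).
\end{equation}
The linear parts of $X_\pm$ contribute exactly
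$\av{l_+\cdot(\zeta_t-\zeta)-l_-\cdot(\zeta_t+\zeta)}$ to each side. Terms
of degree three or more contribute $O(b^3\delta)$.

It remains to pair the quadratic terms of (\ref{eqn:taylor}), which have
size $O(a)$, with the three terms of (\ref{eqn:zeta}). Their pairing with
$\zeta_1$ is $O(a\delta^{3/2})$. The term $k_2$ has mean zero, so it does
not pair with $\zeta_0$, and it satisfies $k_2\cdot y_+=O(a\delta)$. The
radial term is a multiple of $y_\pm$. It therefore pairs with $\zeta_0$ to
give $O(a\delta^2)$, and with $(l_+\cdot l_-)y_+$ to give
$O(a^2|\alpha|)$. The latter is $O(\delta^3)$ by (\ref{eqn:hopf}). This
proves (\ref{eqn:WH}).

By (\ref{eqn:conformal}) and (\ref{eqn:Hzeta}), we now have
\[
B=\phi\cdot\beta+(2\W-\Hh)(X_+,X_-)-\tfrac12|\Pi\phi|^2
+\tfrac14a^2|v_+\cdot\bar v_-|^2+O(\delta^{5/2}).
\]

\smallskip\noindent\emph{Step 3: pair the two Taylor series.}
Let $f$ be homogeneous of degree $j$ in $z,\bar z$, and $g$ homogeneous of
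degree $j'$ in $w,\bar w$. Terms of different frequencies are orthogonal.
If both have frequency $k$, then
\[
(2\W-\Hh)(f,g)=(jj'+k^2-2j-2j')\av{f\cdot g}.
\]
Terms with $j+j'\ge5$ are $O(b^5)$. By (\ref{eqn:taylor}), the others are
as follows.
\[
\begin{array}{c|c|c}
(j,j',k)&\text{factor}&\av{f\cdot g}\\ \hline
(1,1,1)&-2&\frac12a\alpha\\
(2,2,2)&0&O(a^2)\\
(2,2,0)&-4&\frac1{16}a^2|v_+|^2|v_-|^2+O(\delta^4)\\
(3,1,1),\ (1,3,1)&-4&O(a^2|\alpha|+a^2\delta)=O(\delta^3)
\end{array}
\]
Adding these gives $B=\phi\cdot\beta-a\alpha-\mathfrak g+O(\delta^{5/2})$.
\end{proof}

\subsection{Flux balance}

\begin{proposition}[Flux balance]\label{prop:flux}
At the point $\sx\in\mathcal X$,
\[
dG+2\pi\sum_{\text{necks}}(\phi\cdot d\beta-a\,d\alpha)=O(\delta^2).
\]
\end{proposition}

\begin{proof}
We evaluate the terms in (\ref{eqn:extflux}). From (\ref{eqn:tension}) and
(\ref{eqn:jacobi}),
\[
\partial_t\W(h,\psi)=
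\av{-(|\nabla u|^2-|\nabla U|^2)\,h\cdot\psi
-(\nabla U\cdot\nabla h)|\psi|^2+h\cdot\tau}.
\]
The last two terms are $O(\delta^2)$ by Lemma~\ref{lem:onesided}. At a cut
point, so is the first, and $\W(h,\psi)=O(b)$ on $|z|=b$. Thus cut points
contribute $O(\delta^2)$.

On the half $|z|\ge b$ of a neck, (\ref{eqn:half}) gives
$h\cdot\psi=\dot y_+\cdot l_-+O(\delta)$, and
\[
(|\nabla u|^2-|\nabla U_+|^2)\,h\cdot\psi
=(2\nabla l_+\cdot\nabla l_-+|\nabla l_-|^2)\,\dot y_+\cdot l_-+O(\delta^2).
\]
The main term is odd under $\theta\mapsto\theta+\pi$, so its mean vanishes.
We may therefore evaluate $\W(h,\psi)$ on the middle circle, at the cost of
an error $O(\delta^2)$.

There we expand $h$ in its Taylor series. Since $\dot y_+\cdot y_+=0$, the
constant term contributes
$\dot y_+\cdot(\phi-\av{X_+}')=\dot y_+\cdot\phi+O(a^2)$. The part of
$\psi$ of frequency one is $l_-+O_1(\delta^{3/2})$, by (\ref{eqn:zeta}). So
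the linear term contributes
\[
-2\av{\Ree(\dot v_+z)\cdot l_-}+O(\delta^2)
=-a\Ree(\dot v_+\cdot v_-)+O(\delta^2).
\]
The quadratic term is orthogonal to $l_-$ and $\psi-l_-=O_1(\delta)$, so
all remaining terms contribute $O(a\delta)$.

By symmetry, the other half of the neck gives
$-\dot y_-\cdot\phi-a\Ree(v_+\cdot\dot v_-)+O(\delta^2)$. The sum of the
two halves is $\phi\cdot\dot\beta-a\dot\alpha+O(\delta^2)$, as required.
\end{proof}

\subsection{A one-sided \L{}ojasiewicz inequality}

\begin{lemma}\label{lem:loj}
Let $G,Q_1,\dots,Q_k$ be analytic near a compact semianalytic set
$\mathcal X$. Assume that $G$ has a critical point in $\mathcal X$ and
vanishes at all such points. There are $\theta_0,\mu_0,C>0$ with the
following property. Suppose $0<\mu<\mu_0$, $\sx\in\mathcal X$ and
$\xi\in\R^k$ satisfy
\begin{enumerate}
\item[(i)] $|dG+\sum_j\xi_j\,dQ_j|\le\mu$;
\item[(ii)] $\xi_j^2\le\mu$ and $|\xi_jQ_j|\le\mu$ for each $j$;
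\item[(iii)] for each $j$, either $Q_j^2\le\mu$ or $\xi_jQ_j\le0$.
\end{enumerate}
Then $G+\frac12\sum_j\xi_jQ_j\le C\mu^{1+\theta_0}$.
\end{lemma}

\begin{proof}
For each $\mu$, the conditions define a nonempty compact set of pairs
$(\sx,\xi)$. Let $\Phi(\mu)$ be the maximum of $G+\frac12\xi\cdot Q$ on
this set. The set of triples $(\mu,\sx,\xi)$ attaining the maximum is
globally subanalytic for $\mu\le1$. By definable choice and Puiseux
expansion \cite{vdDM}, there are maximizers $(\sx(\mu),\xi(\mu))$ which,
for small $\mu$, are convergent power series in $\mu^{\theta_0}$. Here
$1/\theta_0$ is a positive integer. At $\mu=0$ we have $\xi=0$ and $dG=0$,
so $\Phi(0+)=0$. For $\mu>0$,
\[
\Phi'=\Bigl(dG+\sum\xi_j\,dQ_j\Bigr)(\sx')
+\tfrac12\sum(\xi_j'Q_j-\xi_jQ_j').
\]
The first term is at most $C\mu^{\theta_0}$ by (i).

Fix $j$ such that neither $\xi_j$ nor $Q_j$ vanishes identically. Let their
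leading terms be $A\mu^{d}$ and $B\mu^{d'}$. By (ii), $d\ge1/2$ and
$d+d'\ge1$. We have
\[
\bigl|\xi_j'Q_j-\xi_jQ_j'-(d-d')AB\mu^{d+d'-1}\bigr|\le C\mu^{\theta_0}.
\]
If $d+d'>1$, the leading term is itself at most $C\mu^{\theta_0}$. If
$d=d'$, it vanishes. Otherwise $d'<1/2<d$. Then $Q_j^2>\mu$ for small
$\mu$, and (iii) gives $AB<0$, so the leading term is negative. Thus
$\Phi'\le C\mu^{\theta_0}$, and we integrate from $0$.
\end{proof}

\subsection{The discrete \L{}ojasiewicz estimate}

\begin{proposition}\label{prop:estimate}
There is $\kappa_0\in(1/2,1)$, depending only on $\mathbf C_0$, with the
following property. For every sequence as in Section~\ref{sect:necks},
rescaled by its good radius, we have along a subsequence
\[
\|T\|(B_1)-\Theta_0\le E^{\kappa_0}-c\rho^4,\qquad c>0.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:loj} to the function $G$ of
Subsection~\ref{sect:reduction}, with the $Q_j$ running through $\alpha$
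and the components of $\beta$ at all double points. The exponent $\theta_0$
depends only on $\mathbf C_0$. Choose $\eta>0$ and $0<\theta_1<1/4$ with
$(2-\eta)(1+\theta_0)>2+2\theta_1$, and put $\mu=\delta^{2-\eta}$. Every
quantity which is $O(\delta^2)$ is eventually less than $\mu$.

At cut points let all multipliers $\xi_j$ be zero. At a neck, assign the
multiplier $2\pi\phi$ to $\beta$. Assign $-2\pi a$ to $\alpha$ if
$a\ge\delta^2$, and $0$ otherwise.

Condition (i) holds by Proposition~\ref{prop:flux}. Condition (ii) holds
because $a$, $\phi$ and $\beta$ are $O(\delta)$, while
$a\alpha=O(\delta^2)$ by (\ref{eqn:hopf}). Condition (iii) holds for
$\beta$ since $\beta=O(\delta)$. If $a\ge\delta^2$, then (\ref{eqn:hopf})
gives $\alpha\ge-O(\delta)$. So $\alpha^2>\mu$ implies $\alpha>0$, and
(iii) holds for $\alpha$ too.

If $a<\delta^2$, then (\ref{eqn:hopf}) gives $-a\alpha\le O(\delta^3)$.
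Hence Proposition~\ref{prop:area} and (\ref{eqn:gain}) yield
\[
|\Gamma^*|-|\Lambda|
\le G+\tfrac12\xi\cdot Q-c\gamma^2+O(\delta^{5/2})
\le-c\gamma^2+\delta^{2+2\theta_1}.
\]
Recall that $\delta=\gamma+\rho_*^{1/2}$, that
$\rho_*=\max\{\rho_1,\rho^5\}$, and that $C^{-1}\rho^2\le\gamma\to0$. The
right-hand side is therefore at most $-c\rho^4+C\rho_1^{1+\theta_1}$. Now
use $|\Lambda|=3\Theta_0$ and Proposition~\ref{prop:collars}(d), whose
error is $O(\delta^4)$ and is absorbed in the same way. Since
$\rho_1=E^{1/2}\log(1/E)$, any $\kappa_0\in(\frac12,\frac{1+\theta_1}2)$
will do.
\end{proof}

\begin{proposition}\label{prop:discrete}
Suppose $\mathbf C_0$ is a tangent cone of $L$ at the origin, and fix
$\kappa\in(1/2,\kappa_0)$. There are $\varepsilon_0,R_0>0$ such that
(\ref{eqn:main}) holds whenever $R<R_0$ and
$\mathbf d(L_R,\mathbf C_0)<\varepsilon_0$.
\end{proposition}

\begin{proof}
Otherwise (\ref{eqn:main}) fails at scales $R_i\to0$ with
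$\mathbf d(L_{R_i},\mathbf C_0)\to0$. Every subsequential limit of
$T_i=L_{R_i}$ is a cone which agrees with $\mathbf C_0$ on an annulus, so
$T_i\to\mathbf C_0$. By (\ref{eqn:mono}), the assumptions
(\ref{eqn:setting}) hold with $E_i=CE(R_i)$. Let $R_i'\in(1,2)$ be the good
radius. Proposition~\ref{prop:estimate} gives, along a subsequence,
\[
m(R_i)\le m(R_i'R_i)\le E_i^{\kappa_0}+CR_i\le CE(R_i)^{\kappa_0}.
\]
Since $E(R_i)\to0$ and $\kappa<\kappa_0$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
Let $T_i\to\mathbf C_0$ be area-minimizing cones with
$\|T_i\|(B_1)\ge\Theta_0$. Since $x^\perp=0$, we may take $E_i$ as small as
we wish, and $\sigma^0$ does not depend on this choice. Arrange that
$\rho_1\le(\sigma^0)^5$ at each double point with $\sigma^0>0$. If
$\|T_i\|(B_1)>\Theta_0$, arrange also that $E_i^{\kappa_0}$ is less than
the difference. Proposition~\ref{prop:estimate} then forces
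$\|T_i\|(B_1)=\Theta_0$ and $\rho=0$ along a subsequence.

Near a double point with $\sigma^0>0$, the link therefore consists of two
smooth discs. If $\sigma^0=0$, there is a point $q$ of density at least
$3/2$. For cones, Lemmas~\ref{lem:annulus} and~\ref{lem:nodrift} hold with
$\rho_*=0$, by the same proofs. So the link near $q$ consists of two
conformal punctured discs with $|u-q|\asymp|z|$. In both cases, Step~2 of
Proposition~\ref{prop:collars} shows that the parametrizations are harmonic
maps with uniformly bounded Euclidean gradient. They extend smoothly over
$z=0$ and converge smoothly to the sheets of $\Lambda$. Hence the link is a
minimal immersion of $\Sigma$ converging smoothly to $F$.
\end{proof}

\begin{remark*}
The errors in Proposition~\ref{prop:estimate} are absorbed because of
(\ref{eqn:gain}). This uses the fact that a connected limit at a double
point is a conic, whose ends differ from their asymptotic planes by a
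nonzero term of order $1/r$. At a triple point one may meet the cubic
$z_1z_2(z_1+z_2)=1$, whose ends approach their asymptotes like $1/r^2$. We
do not know a substitute for (\ref{eqn:gain}) in that case.
\end{remark*}

\section{Uniqueness of the tangent cone}\label{sect:unique}

\subsection{Summability of the radial variation}

Put $\nu=1-1/(2\kappa)\in(0,1/2)$. The following is a form of the
summation lemma in \cite[Section~5]{Li}.

\begin{lemma}\label{lem:sum}
Suppose $m(4R_2)\le1$ and (\ref{eqn:main}) holds for all
$R\in[R_1,R_2]$. Then
\[
\mathbf d(L_{R_1},L_{R_2})\le Cm(4R_2)^\nu.
\]
\end{lemma}

\begin{proof}
For these $R$,
\begin{equation}\label{eqn:step}
m(4R)\le m(R)+E(R)\le2E(R)^\kappa.
\end{equation}
By concavity of $t\mapsto t^\nu$,
\[
m(4R)^\nu-m(R/4)^\nu\ge\nu\,m(4R)^{-1/(2\kappa)}E(R)\ge cE(R)^{1/2}.
\]
Let $\vartheta$ be a test form in the definition of $\mathbf d$. Since $L$
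has no boundary, Cartan's formula and (\ref{eqn:mono}) give
\[
\Bigl|R\frac{d}{dR}L_R(\vartheta)\Bigr|=|L_R(\iota_xd\vartheta)|
\le C\int_{B_2\setminus B_{1/2}}|x^\perp|\,d\|L_R\|\le CE(R)^{1/2}.
\]
Combine the last two estimates and integrate against $dR/R$. The integral
telescopes to at most $Cm(4R_2)^\nu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\varepsilon_0,R_0$ be as in Proposition~\ref{prop:discrete}, and let
$C$ be the constant in Lemma~\ref{lem:sum}. Since $\mathbf C_0$ is a
tangent cone and $m(0+)=0$, there is $R_2<R_0$ with
\[
\mathbf d(L_{R_2},\mathbf C_0)<\varepsilon_0/4,\qquad
m(4R_2)\le1,\qquad Cm(4R_2)^\nu<\varepsilon_0/4.
\]
If $\mathbf d(L_R,\mathbf C_0)<\varepsilon_0$ on an interval $[R_1,R_2]$,
then Proposition~\ref{prop:discrete} and Lemma~\ref{lem:sum} improve this
bound to $\varepsilon_0/2$. The distance is continuous in $R$, so the bound
holds for all $R\le R_2$. Therefore (\ref{eqn:main}) holds at all these
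scales.

Apply Lemma~\ref{lem:sum} on $[R_1,R]$, and let $R_1\to0$ along a sequence
with limit $\mathbf C_0$. We obtain
\[
\mathbf d(L_R,\mathbf C_0)\le Cm(4R)^\nu\longrightarrow0.
\]
Every tangent cone thus agrees with $\mathbf C_0$ on an annulus, and so
equals $\mathbf C_0$.

Finally, (\ref{eqn:step}) gives $m(R/4)\le m(4R)-c\,m(4R)^{1/\kappa}$.
Hence $m^{1-1/\kappa}$ increases by a definite amount each time the radius
is divided by $16$. It follows that
$m(R)\le C|\log R|^{-\kappa/(1-\kappa)}$, which gives the stated rate of
convergence. \qed

\end{document}
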